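\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\B{\mathcal B}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\one{\mathbf 1}
\def\Const{{\rm Const.}\,}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral analysis and asymptotic completeness\\
on manifolds with corners of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to unitary equivalence, the continuous part of the Laplacian of an
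exact b-metric on a compact manifold with corners of any codimension. There is no
singular continuous spectrum, and the wave operators attached to the
$L^2$-eigenfunctions of the boundary faces are asymptotically complete. This proves
the description of the continuous spectrum conjectured by Melrose in 1995, and extends
results known for corners of codimension two. The proof compares each end with a
two-sided cylinder. It applies to the Hodge Laplacian, to short-range perturbations,
and to warped metrics whose channels have non-quadratic dispersion. We also show that
eigenvalues can accumulate at a finite energy, which is impossible without corners.
\end{abstract}

\textbf{2020 Mathematics Subject Classification:} 58J50, 35P25, 47A40, 81U10.

\smallskip

\textbf{Keywords:} Manifolds with corners, b-metrics, Mourre estimate, asymptotic
completeness.

\section{Introduction}

The interior of a compact manifold with corners becomes a complete Riemannian manifold
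when each boundary hypersurface is pushed to infinity along a cylinder. If no two
hypersurfaces meet, the ends are asymptotically cylindrical and the spectral theory is
well understood \cite{Don84,Gui89,Mel93,RT13}. If they do meet, the cross-sections are
non-compact and carry continuous spectrum of their own. Melrose conjectured
\cite[Conj.~7.1]{Mel95} that the spectrum is then made of eigenvalues of finite
multiplicity and of half-lines issuing from the $L^2$-eigenvalues of the boundary
faces. Lauter and Nistor \cite{LN01} identified the spectrum as a set. Finer results
are available for corners of codimension two and metrics of product type. In that
case, M\"uller \cite{Mul96} studied the continuous spectrum with index theory in view,
and Cano Garc\'ia proved a Mourre estimate, the absence of singular continuous
spectrum and asymptotic completeness \cite{Can12,Can13,Can15}. To our knowledge, the
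last two properties have remained open on general manifolds with corners of
codimension three or more. We prove them here in every codimension, and without
assuming that the metric is a product near the boundary.

Our starting point is an idea of Richard and Tiedra de Aldecoa \cite{RT13}. They
compare a cylindrical end with the full cylinder $\R\times\Sigma$, in a second Hilbert
space, and they carry the generator of dilations $A_0$ of $\R$ to the manifold by the
formula $A=JA_0J^*$, with $J$ a cutoff. This choice is particularly useful in the
presence of corners. On the full cylinder the longitudinal momentum is conserved, and
its sign tells whether a state leaves through the end, however complicated the motion
in the cross-section may be. Each hypersurface can therefore be treated separately.

The model is the following. Let $X$ be a compact manifold with corners, with interior
$M$, boundary hypersurfaces $X_1,\ldots,X_N$ and defining functions
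$\rho_1,\ldots,\rho_N$. We consider b-metrics
\begin{equation}\label{metric}
g=\sum_{j=1}^N\alpha_j\,\frac{\d\rho_j^2}{\rho_j^2}+h,
\end{equation}
where $h$ is a smooth symmetric tensor on $X$ and the $\alpha_j\in C^\infty(X)$ are
strictly positive. The metric is \emph{exact} if $\alpha_j=1$ for all $j$. Our main
example of Hamiltonian $H$ is the Laplacian $\Delta_g\ge0$. The general class, given
in Assumption \ref{ass}, allows vector bundles and coefficients that converge at a
power rate.

There is one reference system for each $I\subset\{1,\ldots,N\}$. If $M_I$ is the
interior of $\bigcap_{j\in I}X_j$, then $H$ is asymptotic near this face to an operator
$H_I$ on $\R^I\times M_I$ which is invariant under the translations of $\R^I$. Its
fibre at momentum $\xi$ is an operator $H_I(\xi)$ on $M_I$ of the same kind as $H$. For
an exact metric one has $H_I(\xi)\simeq|\xi|^2+\Delta_{M_I}$, with $\Delta_{M_I}$ the
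Laplacian of the induced metric. A cutoff $J_I$ sends functions on $\R^I\times M_I$ to
functions on $M$.

Section \ref{Sec_spec} contains the spectral analysis, for which long-range
coefficients are allowed. The conjugate operator is the sum over the hypersurfaces of
the operators used in \cite{RT13}. We obtain in Proposition \ref{Mourre} a Mourre
estimate outside a closed countable set, and in Proposition \ref{LAP} a limiting
absorption principle and the absence of singular continuous spectrum.

Section \ref{Sec_scat} is devoted to short-range scattering. Our main result, Theorem
\ref{complete}, says that every state is an orthogonal sum of states which move off
along $\R^I$ while staying bound in $M_I$. For an exact metric it follows (Corollary
\ref{Melrose}) that the continuous part of $\Delta_g$ is unitarily equivalent to
\begin{equation}\label{model}
\bigoplus_{I\ne\varnothing}\ \bigoplus_{\tau\in\sigma_{\rm p}(\Delta_{M_I})}
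\big(|\xi|^2+\tau\big)\quad\hbox{in}\quad
\bigoplus_{I\ne\varnothing}\ \bigoplus_{\tau\in\sigma_{\rm p}(\Delta_{M_I})}
L^2\big(\R_+^I\big)\otimes\ker(\Delta_{M_I}-\tau).
\end{equation}
This settles the part of Melrose's conjecture that concerns the continuous spectrum.
For the point spectrum, we show that the multiplicities are finite away from the
thresholds $\tau$ in \eqref{model}, and at all energies for a generic metric with
arbitrarily prescribed boundary values (Proposition \ref{generic}). We do not decide
whether an exceptional metric can have an eigenvalue of infinite multiplicity located
exactly at a threshold. The Appendix gives a metric whose eigenvalues accumulate at a
threshold.

Several tools come from the theory of Schr\"odinger operators. The induction behind the
Mourre estimate is that of the many-body problem \cite{FH82,PSS81}; see \cite{DI99} for
many-body methods in multistratified media. Lemma \ref{Enss} is an estimate of the type
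introduced by Enss \cite{Ens78}, and Lemma \ref{key} is related to minimal velocity
bounds \cite{DG97}. On the other hand, we use neither the vector field of Graf
\cite{Gra90} nor the radiation estimates of Yafaev \cite{Yaf93}. Both rely on a
quadratic kinetic energy, whereas the eigenvalues of $H_I(\xi)$ are in general not
quadratic in $\xi$ when the $\alpha_j$ are not constant. We make no assumption on these
eigenvalues or on the decay of the eigenfunctions.\\

\noindent
{\bf Notations:} We set $\R_\pm:=\{x\in\R\mid\pm x>0\}$ and
$\langle x\rangle:=(1+x^2)^{1/2}$. The characteristic function of the set defined by a
condition is written $\one(\cdots)$. Scalar products are linear in the second
argument. For a self-adjoint operator $H$, we write $E^H$ for the spectral measure and
$\sigma_{\rm p}(H)$ for the set of eigenvalues. In subscripts, $j$ stands for $\{j\}$.

\section{Reference system}\label{Sec_ref}

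We first study the dynamics along one two-sided cylinder, with an abstract
cross-section. Let $K$ be a self-adjoint operator in a separable Hilbert space
$\mathfrak h$, and let $a\in\B(\mathfrak h)$ satisfy $a\ge c_0>0$. The operators $a$
and $K$ need not commute. In $L^2(\R;\mathfrak h)$ we set $P:=-i\partial_x$, and we
define $H_0:=aP^2+K$ as the operator whose Fourier transform is
$\int_\R^\oplus\d\xi\,(K+\xi^2a)$. The next lemma shows that the sign of $P$ fixes the
direction of propagation.

\begin{Lemma}[Propagation for $H_0$]\label{prop}
Let $\phi\in C^\infty_{\rm c}(\R_\pm)$. There exists $v>0$ such that, for each integer
$n\ge1$,
$$
\big\|\one(x\le r+v|t|)\,\e^{-itH_0}\phi(P)\,\one(x\ge r+R)\big\|
\le\Const(1+R+|t|)^{-n}
$$
for all $r\in\R$, $R\ge0$ and $\pm t\ge0$.
\end{Lemma}

\begin{proof}
Since $a$ is bounded, the Dyson series shows that
$\zeta\mapsto U_t(\zeta):=\e^{-it(K+\zeta^2a)}\in\B(\mathfrak h)$ is entire. For
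$\zeta=\xi-iy$ and $u$ in the domain of $K$ one has
$$
\tfrac\d{\d t}\|U_t(\zeta)u\|^2
=-4\xi y\,\big\langle U_t(\zeta)u,a\,U_t(\zeta)u\big\rangle.
$$
Hence $\|U_t(\zeta)\|\le\e^{-2c_0\xi ty}$ if $y\ge0$ and $\xi t\ge0$. With
$v:=c_0\,{\rm dist}(0,\supp\phi)$, we get
$$
\big\|\e^{is\zeta}U_t(\zeta)\big\|\le\e^{-y(2v|t|-s)}
\qquad(s\in\R,\ \xi\in\supp\phi,\ y\ge0,\ \pm t\ge0).
$$
The operator $\e^{-itH_0}\phi(P)$ is the convolution with
$k_t(s):=(2\pi)^{-1}\int\d\xi\,\phi(\xi)\e^{is\xi}U_t(\xi)$. Take a smooth extension
$\widetilde\phi$ of $\phi$, supported in $\{\xi\in\supp\phi,\ |y|\le1\}$, with
$|\bar\partial\widetilde\phi|\le\Const|y|^n$.Stokes' formula in the lower half-plane gives, for $s\le2v|t|$,
$$
\|k_t(s)\|\le\Const\int_0^1\d y\,y^n\e^{-y(2v|t|-s)}\le\Const(1+2v|t|-s)^{-n-1}.
$$
Only the values $s\le v|t|-R$ contribute to the operator in the statement, so the
claim follows from Young's inequality.
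\end{proof}

\begin{Corollary}\label{escape}
On the subspace $\Ran\one(\pm P>0)$, the operator $H_0$ is purely absolutely
continuous, and $\one(x\le r)\e^{-itH_0}\to0$ strongly as $t\to\pm\infty$ for each
$r\in\R$.
\end{Corollary}

\begin{proof}
The vectors $\phi(P)u$, with $\phi\in C^\infty_{\rm c}(\R_\pm)$ real and $u$ compactly
supported, are dense in this subspace. Lemma \ref{prop} gives the second claim for
them. It also shows that $t\mapsto\langle u,\e^{-itH_0}\phi(P)^2u\rangle$, whose
modulus is even, is integrable. Their spectral measures are thus absolutely
continuous.
\end{proof}

\section{Manifold with corners}\label{Sec_man}

The hypersurfaces $X_j$ are assumed to be embedded, as is usual. For the sake of
inductive arguments, we allow $X$ and the $X_j$ to be disconnected or empty. Thus $X_j$
is a manifold with corners with the $N-1$ hypersurfaces $X_j\cap X_k$, $k\ne j$.

After multiplying the $\rho_j$ by a large constant, one can choose compatible collars
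\cite[Sec.~1]{AM11}. This means the following. Set $x_j:=-\ln\rho_j$. Then
$$
U_I:=\{p\in M\mid x_j(p)>0\hbox{ for all }j\in I\}
$$
is identified with $\R_+^I\times M_I$, the $x_j$ with $j\in I$ being the coordinates of
the first factor. For $I\subset L$, the identification of $U_L$ results from that of
$U_I$ and from the collars of $M_I$. We set $P_j:=-i\partial_{x_j}$ and
$M_\varnothing:=M$.

We fix a metric $g_0$ on $M$ and a Hermitian bundle with a unitary connection $\nabla$,
all of product form on each $U_I$. Let $\H$ and $\H_I$ be the spaces of $L^2$-sections
over $M$ and over $\R^I\times M_I$. The Sobolev spaces over $M$ are denoted by $\H^s$,
with norms $\|\cdot\|_s$. For a differential operator
$L=\sum_{k\le2}b_k\cdot\nabla^k$, with $b_2$ symmetric, and a function $w>0$, we write
$L=O(w)$ if the $b_k$ and each of their covariant derivatives are bounded by a multiple
of $w$.

\begin{Assumption}\label{ass}
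The operator $H=O(1)$ is symmetric on $C^\infty_{\rm c}(M)$, and its principal symbol
is scalar and at least $c_0|\zeta|_{g_0}^2$ for some $c_0>0$. Moreover, there is
$\nu>0$ such that for each $j$:
\begin{enumerate}
\item[(a)] $[P_j,H]=O\big(\langle x_j\rangle^{-1-\nu}\big)$ on $U_j$;
\item[(b)] the operator on $\R\times M_j$ obtained by letting $x_j\to\infty$ in the
coefficients of $H$ has the form $H_j=a_jP_j^2+K_j$, with $a_j$ a function on $M_j$ and
$K_j$ an operator on $M_j$.
\end{enumerate}
We call $H$ \emph{short-range} if, in addition, there is $\mu>1$ such that
$H-H_j=O\big(\langle x_j\rangle^{-\mu}\big)$ on $U_j$ for each $j$.
\end{Assumption}

Assumption \ref{ass} is in force from now on. All the manifolds above have bounded
geometry. On such a manifold, a symmetric operator $O(1)$ with uniformly positive
principal symbol is bounded from below and essentially self-adjoint on
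$C^\infty_{\rm c}$, and the domain of its closure is the Sobolev space of order two
\cite{Shu92}. In particular, $\|u\|_2$ is equivalent to $\|u\|+\|Hu\|$. We check next
that the assumption passes to the faces.

\begin{Lemma}[Operators on the faces]\label{faces}
Letting $x_j\to\infty$ for all $j\in I$, in any order, one obtains from $H$ an operator
$$
H_I=\sum_{j\in I}a_{I,j}P_j^2+K_I
$$
in $\H_I$, where $a_{I,j}\ge c_0$ is a function on $M_I$ and $K_I$ acts on $M_I$. For
each $\xi\in\R^I$, the fibre $H_I(\xi):=\sum_{j\in I}a_{I,j}\xi_j^2+K_I$ satisfies
Assumption \ref{ass} on $M_I$, and for $L\supset I$ one has
$$
\big(H_I(\xi)\big)_{L\setminus I}(\xi')=H_L(\xi,\xi').
$$
If $H$ is short-range, then so is $H_I(\xi)$, and $H-H_I=O(w_I)$ on $U_I$ with
$w_I:=\sum_{j\in I}\langle x_j\rangle^{-\mu}$.
\end{Lemma}

\begin{proof}
Let $\ell_j$ denote the operation of letting $x_j\to\infty$ in the coefficients.
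Condition (a) gives $H-\ell_jH=O(\langle x_j\rangle^{-\nu})$. The convergence is
uniform in the other variables, with all derivatives. So the iterated limits exist and
the $\ell_j$ commute. Each $\ell_k$ preserves symmetry, the ellipticity bound, and all
estimates $O(\langle x_j\rangle^{-s})$ with $j\ne k$. It also preserves the property
that $P_j$ occurs only in a term $aP_j^2$. This gives the form of $H_I$ and the
assertions on its fibres. The last estimate follows by writing
$1-\prod_{j\in I}\ell_j$ as a telescopic sum.
\end{proof}

For each $j\in I$, the operator $H_I$ is of the type considered in Section
\ref{Sec_ref}, with $x=x_j$ and $\mathfrak h=L^2(\R^{I\setminus\{j\}}\times M_I)$.

\begin{Remark}[Geometric examples]\label{examples}
A b-metric is a smooth metric on the bundle over $X$ whose sections are the vector
fields tangent to the boundary. If it has the form \eqref{metric}, then on $U_j$ it
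equals $(\alpha_j|_{X_j})\,\d x_j^2+g_j$ up to terms $O(\e^{-x_j})$, with $g_j$ a metric
on $M_j$. Conjugating $\Delta_g$ by the square root of the ratio of the volume densities
of $g$ and $g_0$, we obtain an operator $H$ in $\H$. It satisfies Assumption \ref{ass}
with $a_j=\alpha_j^{-1}|_{X_j}$, and it is short-range.

If $g$ is exact, the limit metric on $\R^I\times M_I$ is a Riemannian product. So
$a_{I,j}=1$, and $K_I$ is unitarily equivalent to $\Delta_{M_I}$. The Hodge Laplacian
of an exact metric is covered in the same way, after conjugation by the positive bundle
map that matches the two $L^2$-norms. In that case $K_I$ consists of $2^{|I|}$ copies of
the Hodge Laplacian of $M_I$.
\end{Remark}

\section{Spectral analysis}\label{Sec_spec}

Fix $\eta\in C^\infty(\R;[0,1])$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on
$[2,\infty)$. The identification operator $J_I:\H_I\to\H$ is the multiplication by
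$\prod_{j\in I}\eta(x_j)$, followed by the extension by zero outside $U_I$. The
thresholds and the critical values of $H$ are the elements of
$$
\T:=\bigcup_{I\ne\varnothing}\sigma_{\rm p}(K_I)\qquad\hbox{and}\qquad
\kappa(H):=\T\cup\sigma_{\rm p}(H).
$$
Both sets are countable, since all the Hilbert spaces are separable.

\subsection{Conjugate operator}

Let $F\in C^\infty(\R;\R)$ vanish on $(-\infty,1]$ and have bounded derivatives of all
orders $\ge1$. On $C^\infty_{\rm c}(M)$ we define
$A_F:=\frac12\sum_j\big(F(x_j)P_j+P_jF(x_j)\big)$. Then
\begin{equation}\label{comm}
i[H,A_F]=\sum_j\Big([H,F(x_j)]\,\partial_{x_j}+F(x_j)[H,\partial_{x_j}]
+\tfrac12[H,F'(x_j)]\Big).
\end{equation}
By Assumption \ref{ass}(a), this is a second order operator $O(1)$, with bounds that
depend on $F$ only through the bounds on its derivatives. For $f(x):=x\,\eta(x)^2$ we
get
$$
A:=A_f=\sum_jJ_j\,\tfrac12(x_jP_j+P_jx_j)\,J_j^*,\qquad
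B:=i[H,A]\in\B(\H^2,\H).
$$
We denote by $A^j$ the analogue of $A$ on $M_j$.

\begin{Lemma}\label{Bj}
Let $\sigma:=\nu^2/(1+\nu)$. Then $B=B_j+O(\langle x_j\rangle^{-\sigma})$ on $U_j$,
where $B_j$ is the translation invariant operator on $\R\times M_j$ with fibres
$$
B_j(\xi):=2a_j\xi^2+i\big[H_j(\xi),A^j\big].
$$
Moreover, $B_j(\xi)-B_j(0)$ is $\xi^2$ times a bounded function.
\end{Lemma}

\begin{proof}
Replacing $H$ by $H_j$ in \eqref{comm} gives $B_j$ on $\{x_j>2\}$. The error is
$O(\langle x_j\rangle^{-\nu})$, except for the terms $f(x_k)[H-H_j,\partial_{x_k}]$ with
$k\ne j$. These are
$$
O\big(\langle x_k\rangle
\min\{\langle x_k\rangle^{-1-\nu},\langle x_j\rangle^{-\nu}\}\big)
=O\big(\langle x_j\rangle^{-\sigma}\big).
$$
The function in the last claim is $2a_j-\sum_{k\ne j}f(x_k)\partial_{x_k}a_j$.
\end{proof}

\begin{Lemma}\label{regular}
The operator $A$ is essentially self-adjoint on $C^\infty_{\rm c}(M)$, and $H$ is of
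class $C^{1,1}(A)$ in the sense of \cite{ABG}. Every eigenvector $u$ of $H$ satisfies
$\langle u,Bu\rangle=0$.
\end{Lemma}

\begin{proof}
Let $\gamma_s$ be the flow of $f(x)\partial_x$ on $\R$, and let $|s|\le1$. Then
$\gamma_s(x)=x$ for $x\le1$ and $\gamma_s(x)=\e^sx$ for $x\ge2\e$. So $\gamma_s'-1$ and
each of its derivatives are bounded by $\Const|s|$. The flow $\Gamma_s$ of
$\sum_jf(x_j)\partial_{x_j}$ acts by $\gamma_s$ on each $x_j$, and it lifts to the
bundle by the product structure. The unitary group
$u\mapsto\prod_j\gamma_s'(x_j)^{1/2}\,u\circ\Gamma_s$ preserves $C^\infty_{\rm c}(M)$
and $\H^2$. By Nelson's lemma, it is $\e^{isA}$ and $C^\infty_{\rm c}(M)$ is a core for
its generator.

Set $H^{(s)}:=\e^{-isA}H\e^{isA}$ and $B^{(s)}:=\e^{-isA}B\e^{isA}$, so that
$\frac\d{\d s}H^{(s)}=B^{(s)}$ on $C^\infty_{\rm c}(M)$. Up to errors bounded by
$\Const|s|$, the coefficients of $B^{(s)}$ are those of $B$ composed with
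$\Gamma_{-s}$. Move one coordinate at a time, and use either $B=O(1)$ or Lemma
\ref{Bj}. The composition then changes a coefficient by at most
$$
\Const\sum_j\min\big\{|s|\langle x_j\rangle,\langle x_j\rangle^{-\sigma}\big\}
\le\Const|s|^{\sigma/(1+\sigma)}.
$$
By the group property, $s\mapsto H^{(s)}\in\B(\H^2,\H)$ is therefore differentiable in
norm, with a locally H\"older continuous derivative. Inversion being smooth, the same
is true of $s\mapsto(H^{(s)}-i)^{-1}$. This implies the class $C^{1,1}(A)$.

Finally, an eigenvector $u$ satisfies $\langle\e^{-isA}u,(H^{(s)}-H)u\rangle=0$. We
divide by $s$ and let $s\to0$.
\end{proof}

\subsection{Mourre estimate}

We write the estimate in a form that involves only differential operators, and is
therefore easy to localise:
\begin{equation}\label{ME}
\langle u,Bu\rangle+C\,\|(H-\lambda)u\|^2\ge c\,\|u\|^2\qquad\hbox{for all }u\in\H^2.
\end{equation}
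The localisation uses the following partition of unity. For $R\ge1$, set
$\theta_j:=\frac\pi2\eta(x_j/R)$ and
\begin{equation}\label{partition}
\chi_j:=\sin\theta_j\prod_{k<j}\cos\theta_k\quad(1\le j\le N),\qquad
\chi_0:=\prod_{k=1}^N\cos\theta_k.
\end{equation}
Then $\sum_{j=0}^N\chi_j^2=1$, the support of $\chi_0$ is compact, and
$\supp\chi_j\subset\{x_j\ge R\}$ for $j\ge1$. All derivatives of these functions are
$O(R^{-1})$.

\begin{Proposition}[Mourre estimate]\label{Mourre}
The following statements hold.
\begin{enumerate}
\item[(a)] The sets $\T$ and $\kappa(H)$ are closed. Each compact subset of
$\R\setminus\T$ contains finitely many eigenvalues of $H$, counted with multiplicity.
\item[(b)] For each $\lambda\in\R$ and each $c<0$, the estimate \eqref{ME} holds for
some $C>0$.
\item[(c)] For each $\lambda\notin\kappa(H)$, the estimate \eqref{ME} holds for some
$c,C>0$.
\end{enumerate}
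\end{Proposition}

\begin{proof}
We argue by induction on $N$. By Lemma \ref{faces}, we may assume the statements for
all the operators $H_j(\xi)$. This assumption is empty if $N=0$. In particular,
$\T=\bigcup_j\kappa(K_j)$ is closed. Fix $\lambda\in\R$.

(i) We claim that for every $c<0$, and for some $c>0$ if $\lambda\notin\T$, there is
$C\ge1$ such that
\begin{equation}\label{MEj}
\langle u,B_j(\xi)u\rangle+C\,\|(H_j(\xi)-\lambda)u\|^2\ge c\,\|u\|^2
\end{equation}
for all $j$, all $\xi\in\R$ and all $u$ in the domain of $K_j$.

For large $|\xi|$, the bound $H_j(\xi)\ge c_0\xi^2-{\rm Const.}$ gives
$\xi^2\|u\|\le\Const\|(H_j(\xi)-\lambda)u\|$. The same upper bound then holds for
$\|K_ju\|$ and for $\|B_j(\xi)u\|$. Thus \eqref{MEj} holds with $c=1$, uniformly for
$\xi$ outside a compact interval.

Now fix $\xi_0$ in that interval. Statement (b) for $H_j(\xi_0)$ gives \eqref{MEj} at
$\xi_0$ with any $c<2c_0\xi_0^2$. If $\xi_0=0$ and $\lambda\notin\T$, then
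$\lambda\notin\kappa(K_j)$, and statement (c) for $K_j$ gives \eqref{MEj} at $\xi_0$
with some $c>0$. The operators $H_j(\xi)-H_j(\xi_0)$ and $B_j(\xi)-B_j(\xi_0)$ tend to
zero in norm as $\xi\to\xi_0$. So \eqref{MEj} persists near $\xi_0$, with $C$ doubled
and $c$ decreased by an arbitrarily small amount. A finite covering proves the claim.

(ii) Take $c$ and $C$ as in (i), and let $q(u)$ be the left-hand side of \eqref{ME}.
The commutators of $\chi_j$ with $H$ and $B$ are $O(R^{-1})$, so
$$
q(u)\ge\sum_{j=0}^Nq(\chi_ju)-\Const R^{-1}\|u\|_2^2.
$$
For $j\ge1$, we regard $\chi_ju$ as a section over $\R\times M_j$, we replace $(H,B)$
by $(H_j,B_j)$ using Lemma \ref{Bj}, and we integrate \eqref{MEj} over $\xi$. This
gives $q(\chi_ju)\ge c\|\chi_ju\|^2-\Const R^{-\sigma}\|u\|_2^2$. For $j=0$, the bound
\begin{equation}\label{relative}
|\langle w,Bw\rangle|\le\Const\|w\|\big(\|w\|+\|(H-\lambda)w\|\big)
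\end{equation}
gives $q(\chi_0u)\ge-\Const\|\chi_0u\|^2$. Given $c'<c$, we take $R$ large and obtain,
for some $C'$,
\begin{equation}\label{MEc}
\langle u,Bu\rangle+(C+1)\|(H-\lambda)u\|^2\ge c'\|u\|^2-C'\|\chi_0u\|^2.
\end{equation}
Note that $\chi_0:\H^2\to\H$ is compact.

(iii) Let $\lambda\notin\T$, so that we can take $c'>0$. An orthonormal sequence of
eigenvectors with eigenvalues tending to $\lambda$ would tend weakly to zero in $\H^2$.
It would then contradict \eqref{MEc} and Lemma \ref{regular}. This proves (a).

(iv) Suppose that, for some $c_1\in\R$, the estimate \eqref{ME} with $c_1$ on the
right-hand side fails for every $C$. There are then unit vectors $u_n$ with
$\langle u_n,Bu_n\rangle+n\|(H-\lambda)u_n\|^2<c_1$. By \eqref{relative}, one has
$(H-\lambda)u_n\to0$. Along a subsequence, $u_n$ tends weakly in $\H^2$ to some
$u\in\ker(H-\lambda)$. Since $\langle u,Bu\rangle=0$, the vectors $w_n:=u_n-u$ satisfy
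$$
\langle w_n,Bw_n\rangle=\langle u_n,Bu_n\rangle+o(1),\qquad\|w_n\|^2\to1-\|u\|^2.
$$
Applying \eqref{MEc} to $w_n$, we find $c_1\ge c'(1-\|u\|^2)$. As $c'<0$ can be taken
arbitrarily close to zero, this forces $c_1\ge0$, which is (b). If
$\lambda\notin\kappa(H)$, then $u=0$ and we can take $c'>0$. So $c_1\ge c'$, and (c)
follows.
\end{proof}

\subsection{Resolvent estimates and absolute continuity}

If $\lambda\notin\kappa(H)$ and $\delta>0$ is small, Proposition \ref{Mourre}(c) gives
$c>0$ such that
\begin{equation}\label{strict}
\langle u,Bu\rangle\ge c\,\|u\|^2\qquad\hbox{for all }
u\in\Ran E^H\big((\lambda-\delta,\lambda+\delta)\big).
\end{equation}

\begin{Proposition}[Limiting absorption principle]\label{LAP}
For $s>1/2$, the operators
$\langle A\rangle^{-s}(H-\lambda\mp i\varepsilon)^{-1}\langle A\rangle^{-s}$ converge
weakly as $\varepsilon\searrow0$, locally uniformly in
$\lambda\in\R\setminus\kappa(H)$. The singular continuous spectrum of $H$ is empty.
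\end{Proposition}

\begin{proof}
By \cite[Thm.~7.4.1]{ABG}, this convergence holds for any operator of class
$C^{1,1}(A)$ with a spectral gap, on the open set where \eqref{strict} is valid. The
hypotheses follow from Lemma \ref{regular} and from the lower bound on $H$. The
spectrum is thus purely absolutely continuous outside the countable set $\kappa(H)$.
\end{proof}

\section{Scattering theory}\label{Sec_scat}

Throughout this section $H$ is short-range. We write the proofs for $t\to+\infty$.
Those for $t\to-\infty$ are obtained by changing the signs of the time and of the
momenta, Section \ref{Sec_ref} having been written for both signs. We set
$$
\H_I^\pm:=\Ran\one\big(\pm P_j>0\hbox{ for all }j\in I\big)\subset\H_I,\qquad
W_I(t):=\e^{itH}J_I\,\e^{-itH_I}.
$$

\subsection{Existence of the wave operators}

For $I\ne\varnothing$, Lemma \ref{faces} shows that $T_I:=HJ_I-J_IH_I$ is a second
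order operator $O(w_I)$, supported where $x_j\ge1$ for all $j\in I$. The derivatives of
$w_I$ are bounded by multiples of $w_I$. So $T_Iw_I^{-1}$ is bounded from $\H_I$ to
$\H^{-2}$, that is,
\begin{equation}\label{T}
\|(H+i)^{-1}T_I\varphi\|\le\Const\|w_I\varphi\|.
\end{equation}
Duhamel's formula then gives, for $t\le t'$,
\begin{equation}\label{Cook}
\big\|(H+i)^{-1}\big(W_I(t')-W_I(t)\big)\varphi\big\|
\le\Const\int_t^{t'}\d s\,\big\|w_I\,\e^{-isH_I}\varphi\big\|.
\end{equation}
This holds first on the domain of $H_I$, and by density for all $\varphi\in\H_I$.

\begin{Proposition}[Existence of the wave operators]\label{exist}
The limits $W_I^\pm:=\slim_{t\to\pm\infty}W_I(t)$ exist on $\H_I^\pm$. They are
isometric and satisfy $\e^{itH}W_I^\pm=W_I^\pm\e^{itH_I}$. For $I\ne\varnothing$, their
ranges lie in $\H_{\rm ac}(H)$.
\end{Proposition}

\begin{proof}
One has $W_\varnothing(t)=1$, so let $I\ne\varnothing$. The vectors
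$\varphi=\prod_{j\in I}\phi(P_j)\varphi_0$, with $\phi\in C^\infty_{\rm c}(\R_+)$ and
$\varphi_0$ compactly supported, are dense in $\H_I^+$. For them, Lemma \ref{prop}
gives $\|w_I\e^{-isH_I}\varphi\|\le\Const\langle s\rangle^{-\mu}$ for $s\ge0$. By
\eqref{Cook} and density, $(H+i)^{-1}W_I(t)$ converges strongly on $\H_I^+$. Next,
$$
W_I(t)(H_I+i)^{-1}-(H+i)^{-1}W_I(t)
=\e^{itH}(H+i)^{-1}T_I\,\e^{-itH_I}(H_I+i)^{-1}.
$$
The right-hand side tends strongly to zero on $\H_I^+$, by \eqref{T} and Corollary
\ref{escape}. Since $(H_I+i)^{-1}\H_I^+$ is dense in $\H_I^+$, the limit $W_I^+$
exists. Corollary \ref{escape} also shows that $(J_I^*J_I-1)\e^{-itH_I}\to0$ strongly
on $\H_I^+$, so $W_I^+$ is isometric. The intertwining relation follows from the
definition. Together with Corollary \ref{escape}, it implies the last claim.
\end{proof}

\subsection{Asymptotic completeness}

We first use only the wave operators of the hypersurfaces. A state orthogonal to the
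range of $W_j^+$ has almost no outgoing component far in the $j$-th end, and this holds
uniformly in the other variables.

\begin{Lemma}\label{Enss}
Let $\phi\in C^\infty_{\rm c}(\R_+;\R)$. For all $R\ge1$ and all $\psi\in\H^2$
orthogonal to $\Ran W_j^+$, one has
$$
\big\|\one(x_j\ge2R)\,\phi(P_j)J_j^*\psi\big\|\le\Const R^{1-\mu}\,\|(H-i)\psi\|.
$$
\end{Lemma}

\begin{proof}
Let $\varphi:=\phi(P_j)\one(x_j\ge2R)\varphi_0$, with $\varphi_0\in\H_j$ of norm one.
Lemma \ref{prop} with $r=R$ gives $\|w_j\e^{-isH_j}\varphi\|\le\Const(R+s)^{-\mu}$ for
$s\ge0$. Using \eqref{Cook} with $t=0$ and $t'\to\infty$, we obtain
$$
|\langle\psi,J_j\varphi\rangle|
=\big|\big\langle(H-i)\psi,(H+i)^{-1}(J_j-W_j^+)\varphi\big\rangle\big|
\le\Const R^{1-\mu}\|(H-i)\psi\|.
$$
It remains to take the supremum over $\varphi_0$.
\end{proof}

The Mourre estimate forces $A$ to grow linearly in time. Since $A$ is a sum of one term
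for each end, this growth requires an outgoing component in at least one of them. The
next lemma makes this argument precise.

\begin{Lemma}\label{key}
A vector orthogonal to $\Ran W_j^+$ for all $j$ belongs to $\H_{\rm pp}(H)$.
\end{Lemma}

\begin{proof}
Such vectors form a subspace $\mathcal N$ which reduces $H$. Since $\kappa(H)$ is
countable, it suffices to show that $E^H(\R\setminus\kappa(H))\mathcal N=\{0\}$.
Suppose the contrary. Then $\mathcal N$ contains a unit vector $\psi$ in a spectral
subspace where \eqref{strict} holds. The vectors $\psi_t:=\e^{-itH}\psi$ lie in
$\mathcal N$, are bounded in $\H^2$, and satisfy
$\langle\psi_t,B\psi_t\rangle\ge c>0$.

For $R\ge2$, let $A_R:=A_F$ with $F(x):=f(x)\big(1-\eta(x/R)\big)$. This is a first
order operator with bounded coefficients, so
$\frac\d{\d t}\langle\psi_t,A_R\psi_t\rangle=\langle\psi_t,i[H,A_R]\psi_t\rangle$. We
derive two incompatible bounds on its expectation.

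(i) By \eqref{comm}, the operators $i[H,A_R]$ are bounded in $\B(\H^2,\H)$ uniformly in
$R$. They agree with $B$ on the set where $x_j<R$ for all $j$. Hence
$$
\big|\big\langle\psi_t,(B-i[H,A_R])\psi_t\big\rangle\big|
\le\Const\sum_j\|\eta(2x_j/R)\psi_t\|.
$$
Since $[H,\eta(2x_j/R)]=O(R^{-1})$, we have
$$
\|\eta(2x_j/R)\psi_t\|\le\|\eta(2x_j/R)\psi\|+\Const|t|/R,
$$
and the first term on the right tends to zero as $R\to\infty$. There is thus
$\varepsilon>0$ such that $\langle\psi_t,i[H,A_R]\psi_t\rangle\ge c/2$ for all large
$R$ and $|t|\le\varepsilon R$. Moreover, the functions $F/R$ are bounded by $2$ and
tend to zero pointwise, so $R^{-1}\langle\psi,A_R\psi\rangle\to0$. Integration in time
gives
\begin{equation}\label{lower}
\liminf_{R\to\infty}R^{-1}
\big\langle\psi_{\varepsilon R},A_R\psi_{\varepsilon R}\big\rangle\ge c\varepsilon/2>0.
\end{equation}

(ii) Fix $j$, and set $u:=J_j^*\psi_t$ and $G(y):=\max\{y,0\}\big(1-\eta(y)\big)$. The
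norms $\|u\|$ and $\|P_ju\|$ are bounded uniformly in $t$. The $j$-th term of
$R^{-1}\langle\psi_t,A_R\psi_t\rangle$ is
$$
m_j(R,t):={\rm Re}\,\big\langle u,G(x_j/R)P_ju\big\rangle.
$$
Let $\delta\in(0,1)$. We can choose real functions
$\beta,\phi\in C^\infty_{\rm c}(\R_+)$ such that
$$
|G-\beta^2|\le\delta\qquad\hbox{and}\qquad
\xi\le\delta(1+\xi^2)+\phi(\xi)^2\quad\hbox{for all }\xi\in\R.
$$
In particular $\beta^2\le3$. With $\beta_R:=\beta(x_j/R)$, one has
${\rm Re}\,\langle u,\beta_R^2P_ju\rangle=\langle\beta_Ru,P_j\beta_Ru\rangle$, and
therefore
$$
m_j(R,t)\le\delta\|u\|\,\|P_ju\|+\delta\|\beta_Ru\|^2+\delta\|P_j\beta_Ru\|^2
+\|\phi(P_j)\beta_Ru\|^2.
$$
For fixed $\delta$, the commutators of $\beta_R$ with $P_j$ and with $\phi(P_j)$ tend to
zero in norm as $R\to\infty$. By Lemma \ref{Enss}, $\|\beta_R\phi(P_j)u\|\to0$
uniformly in $t$. So $\limsup_{R\to\infty}\sup_tm_j(R,t)\le\Const\delta$, with a
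constant independent of $\delta$. Letting $\delta\to0$ and summing over $j$, we get
$$
\limsup_{R\to\infty}\,\sup_{t\in\R}R^{-1}\langle\psi_t,A_R\psi_t\rangle\le0.
$$
This contradicts \eqref{lower}.
\end{proof}

The ranges of the $W_j^\pm$ overlap, because a state can leave through several ends at
once. To separate them, let $\Pi_I(\xi)$ be the projection onto
$\H_{\rm pp}(H_I(\xi))$. It depends measurably on $\xi$, since the RAGE theorem
expresses it as an iterated limit of time averages. We define the channel spaces by
$$
\K_I^\pm:=\Pi_I\H_I^\pm,
$$
where $\Pi_I$ is the operator in $\H_I$ whose Fourier transform is
$\int_{\R^I}^\oplus\d\xi\,\Pi_I(\xi)$. In particular,
$\K_\varnothing^\pm=\H_{\rm pp}(H)$.

\begin{Theorem}[Asymptotic completeness]\label{complete}
Let $H$ satisfy Assumption \ref{ass} and be short-range. Then one has the orthogonal
decompositions
$$
\H=\H_{\rm pp}(H)\oplus\H_{\rm ac}(H),\qquad
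\H_{\rm ac}(H)=\bigoplus_{I\ne\varnothing}W_I^\pm\K_I^\pm.
$$
Consequently, if $W^\pm:\bigoplus_{I\ne\varnothing}\K_I^\pm\to\H$ has the components
$W_I^\pm$, the scattering operator $S:=(W^+)^*W^-$ is unitary.
\end{Theorem}

\begin{proof}
In view of Proposition \ref{exist}, it is enough to show that the spaces
$W_I^+\K_I^+$, with $I=\varnothing$ included, are mutually orthogonal and span $\H$.

(i) Let $I\ne L$, $\varphi\in\K_I^+$ and $\varphi'\in\K_L^+$. Exchanging $I$ and $L$ if
necessary, we pick $k\in L\setminus I$. For almost every $\xi$, the orbit of the
Fourier transform $\widehat\varphi(\xi)$ under $\e^{-itH_I(\xi)}$ is relatively
compact. Dominated convergence then gives
$$
\lim_{r\to\infty}\,\sup_{t\in\R}\big\|\one(x_k>r)J_I\e^{-itH_I}\varphi\big\|=0.
$$
By Corollary \ref{escape}, $\one(x_k\le r)J_L\e^{-itH_L}\varphi'\to0$ as $t\to+\infty$,
for each $r$. Hence
$$
\langle W_I^+\varphi,W_L^+\varphi'\rangle
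=\lim_{t\to+\infty}
\big\langle J_I\e^{-itH_I}\varphi,J_L\e^{-itH_L}\varphi'\big\rangle=0.
$$

(ii) We show by induction on $N$ that these spaces span $\H$. If $N=0$, then $M$ is
compact and $\H=\H_{\rm pp}(H)$. Let $N\ge1$ and fix $j$. For $I\ni j$, let
$J_{jI}:\H_I\to\H_j$ be given by the multiplication by
$\prod_{k\in I\setminus\{j\}}\eta(x_k)$, so that $J_I=J_jJ_{jI}$. Set
$$
W_{jI}(t):=\e^{itH_j}J_{jI}\,\e^{-itH_I}.
$$
The Fourier transform in $x_j$ decomposes $W_{jI}(t)$ and $\Pi_I$ into direct
integrals over $\xi\in\R$. By Lemma \ref{faces}, their fibres are the operators
$W_{I\setminus\{j\}}(t)$ and $\Pi_{I\setminus\{j\}}$ associated with the short-range
operator $H_j(\xi)$ on $M_j$. So, by Proposition \ref{exist} and dominated convergence,
$W_{jI}(t)$ converges strongly on $\H_I^+$. The limit $W_{jI}^+:\H_I^+\to\H_j^+$ is the
direct integral over $\xi>0$ of wave operators of $H_j(\xi)$. The induction
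hypothesis, applied in each fibre, gives
$$
\sum_{I\ni j}W_{jI}^+\,\Pi_I\,(W_{jI}^+)^*=1\qquad\hbox{on }\H_j^+.
$$
On the other hand, the identity $W_I(t)=W_j(t)W_{jI}(t)$ gives $W_I^+=W_j^+W_{jI}^+$.
It follows that
$$
\Ran W_j^+=\sum_{I\ni j}W_I^+\K_I^+.
$$
A vector orthogonal to $W_I^+\K_I^+$ for all $I\ne\varnothing$ is thus orthogonal to
every $\Ran W_j^+$. By Lemma \ref{key}, it lies in
$\H_{\rm pp}(H)=W_\varnothing^+\K_\varnothing^+$.
\end{proof}

\subsection{Exact b-metrics}

For an exact metric the channels are explicit, and we obtain the description announced
in the Introduction.

\begin{Corollary}[Spectrum of an exact b-metric]\label{Melrose}
Let $g$ be an exact b-metric on a compact manifold with corners.
\begin{enumerate}
\item[(a)] The set $\T=\bigcup_{I\ne\varnothing}\sigma_{\rm p}(\Delta_{M_I})$ is closed
and countable. The eigenvalues of $\Delta_g$ outside $\T$ have finite multiplicity, and
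their finite accumulation points lie in $\T$.
\item[(b)] The continuous part of $\Delta_g$ is unitarily equivalent to \eqref{model}.
Thus each eigenvalue $\tau$ of $\Delta_{M_I}$ contributes a half-line $[\tau,\infty)$ of
absolutely continuous spectrum. Its multiplicity is $\dim\ker(\Delta_{M_I}-\tau)$ if
$|I|=1$, and is infinite if $|I|\ge2$.
\end{enumerate}
The same holds for the Hodge Laplacian, with $\Delta_{M_I}$ replaced by $2^{|I|}$ copies
of the Hodge Laplacian of $M_I$.
\end{Corollary}

\begin{proof}
By Remark \ref{examples}, one has $H_I(\xi)=|\xi|^2+K_I$. So the Fourier transform maps
$\K_I^+$ onto $L^2(\R_+^I)\otimes\H_{\rm pp}(K_I)$. The claims follow from Proposition
\ref{Mourre} and Theorem \ref{complete}, the multiplicities being read off in polar
coordinates on $\R_+^I$.
\end{proof}

Eigenvalues located at thresholds can be removed by perturbation, in the spirit of
\cite{Uhl76}. Assume that $X$ is connected, of dimension at least two, with non-empty
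boundary. Fix an exact b-metric, and let $\mathcal G$ be the set of b-metrics that
differ from it by a smooth symmetric tensor on $X$ vanishing on $\partial X$. With the
$C^\infty$ topology, $\mathcal G$ is a Baire space. All its elements are exact and have
the same set $\T$.

\begin{Proposition}[Generic metrics]\label{generic}
For $g$ in a residual subset of $\mathcal G$, no threshold is an eigenvalue of
$\Delta_g$. For these metrics, all the eigenvalues have finite multiplicity.
\end{Proposition}

\begin{proof}
Write $H_g$ for the operator of Remark \ref{examples}. The map
$g\mapsto H_g\in\B(\H^2,\H)$ is continuous. So, for $\tau\in\T$ and $\varphi\in\H$, the
function
$$
g\mapsto\big\|E^{H_g}(\{\tau\})\varphi\big\|
=\inf_{\varepsilon>0}\varepsilon\big\|(H_g-\tau-i\varepsilon)^{-1}\varphi\big\|
$$
is upper semicontinuous, and its points of continuity form a residual set. Since $\T$
is countable and $\H$ is separable, there is a residual set of metrics $g$ at which all
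these functions are continuous.

Take such a $g$, and let $w\in\ker(\Delta_g-\tau)$ be real, with $\tau\in\T$. Let
$g_s:=g+sk$, with $k$ a symmetric tensor compactly supported in $M$. Projecting on the
$\tau$-eigenspace of $H_{g_s}$ and using the continuity, we obtain
$w_s\in\ker(\Delta_{g_s}-\tau)$ with $w_s\to w$ in $L^2$ as $s\to0$. The $w_s$ are
bounded in $\H^1$, so they also converge weakly in $\H^1$. If $q_s$ is the sesquilinear
form of $\Delta_{g_s}-\tau$, then $q_s(w,w_s)=0=q_0(w,w_s)$. Dividing the difference by
$s$ and letting $s\to0$, we find
$$
\int_M\big\langle k,\ \d w\otimes\d w-\tfrac12\big(|\d w|^2-\tau w^2\big)g\big\rangle_g\,
\d{\rm v}_g=0.
$$
As $k$ is arbitrary, $\d w\otimes\d w$ is a multiple of $g$ at each point. Its rank is
at most one, so $\d w=0$. Since $M$ has infinite volume, $w=0$.
\end{proof}

\section{Appendix}

In the absence of corners, the eigenvalues of an exact b-metric have no finite
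accumulation point \cite{Don84,Mel93}. We show that this property is lost in general.
The mechanism is the Efimov effect \cite{Yaf74}, in a configuration close to the
mixed-dimensional ones described in \cite{NT11}.

\begin{Proposition}[Accumulation of eigenvalues]
There is an exact b-metric on a manifold with corners of codimension four whose
eigenvalues accumulate at a finite energy. There is one with corners of codimension
five for which $\T$ is not discrete.
\end{Proposition}

\begin{proof}
The second example is the product of the first with a line, so we construct the first.

(i) Let $m\in C^\infty_{\rm c}(\R^3)$ satisfy $m\ge0$ and $\int m=1$. Set
$\Phi:=m*|\cdot|^{-1}$ and $V:=4\pi m/\Phi$. Then $\Phi>0$ and
$(\Delta_{\R^3}-V)\Phi=0$, so $\Delta_{\R^3}\ge V$. On $\R^4$, define
$$
V_1(z):=V(z_1,z_2,z_3),\qquad V_2(z):=V(z_1,z_2,z_4),\qquad\omega:=\tau-V_1-V_2,
$$
with a constant $\tau>2\max V$. On the product of $\R^4$ with the torus
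$(\R/2\pi\mathbb Z)^2$, take
$$
g:=\d z^2+\omega^{-1}\d\vartheta_1^2+\omega\,\d\vartheta_2^2.
$$
We compactify $\R^4$ as a cube, with defining functions equal to $\e^{\mp z_k}$ near the
faces. Since $\omega$ is independent of $z_k$ for large $|z_k|$, the metric $g$ is an
exact b-metric. On the reducing subspace $\e^{i\vartheta_1}L^2(\R^4)$, the operator
$\Delta_g$ acts as $\tau+L$, with $L:=\Delta_{\R^4}-V_1-V_2$.

For large $R$ and $j\ge1$, one of $V_1,V_2$ vanishes on the support of the function
$\chi_j$ of \eqref{partition}. Localisation gives
$L\ge-\Const(R^{-2}+\chi_0^2)$, so $\sigma_{\rm ess}(L)\subset[0,\infty)$. It therefore
suffices to show that the quadratic form $q$ of $L$ is negative definite on subspaces
of arbitrarily large dimension. We may look for them in the homogeneous Sobolev space
$\dot H^1(\R^4)$, on which $q$ is continuous and in which $C^\infty_{\rm c}(\R^4)$ is
dense.

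(ii) For real $k\in C^\infty_{\rm c}(\R\setminus\{0\})$, set
$$
G_1:=\Phi(z_1,z_2,z_3)k(z_4),\qquad G_2:=\Phi(z_1,z_2,z_4)k(z_3),\qquad F_l:=V_lG_l,
$$
and $u_k:=\Delta_{\R^4}^{-1}(F_1+F_2)\in\dot H^1(\R^4)$. The inequalities
$V_lu_k^2\ge2F_lu_k-V_lG_l^2$ give
$$
q(u_k)\le2\Big(\int V_1G_1^2-\big\langle F_1,\Delta_{\R^4}^{-1}F_1\big\rangle\Big)
-2\big\langle F_1,\Delta_{\R^4}^{-1}F_2\big\rangle.
$$
After a Fourier transform in $z_4$, the term in parentheses equals
$$
4\pi\int\d\xi\,|\widehat k(\xi)|^2\iint\d y\,\d y'\,m(y)m(y')\,
\frac{1-\e^{-|\xi||y-y'|}}{|y-y'|}
\le4\pi\int\d\xi\,|\xi|\,|\widehat k(\xi)|^2.
$$
Now replace $k$ by $k(\cdot/r)$ and let $r\to\infty$. The last integral does not
change. Since $\Delta_{\R^4}^{-1}$ has the kernel $(4\pi^2|z-z'|^2)^{-1}$, we see that
$q(u_{k(\cdot/r)})$ is bounded above by a quadratic form in $k$ which converges to
$8D(k)$, where
$$
D(k):=\pi\int\d\xi\,|\xi|\,|\widehat k(\xi)|^2
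-\iint\d s\,\d t\,\frac{k(s)k(t)}{s^2+t^2}.
$$

(iii) Take $k(s):=b(\varepsilon\ln|s|)$ with $b\in C^\infty_{\rm c}(\R;\R)$. The first
integral in $D(k)$ is the Dirichlet integral of the harmonic extension of $k$ to a
half-plane. Comparison with the radial extension bounds it by
$\pi\varepsilon\|b'\|^2$. The second integral equals
$$
2\iint\d s\,\d t\,\frac{b(\varepsilon s)b(\varepsilon t)}{\cosh(s-t)}
=\varepsilon^{-1}\big(2\pi\|b\|^2+o(1)\big)\qquad(\varepsilon\to0).
$$
Let $b$ range over any finite-dimensional space. Taking $\varepsilon$ small, and then
$r$ large, we get $q(u_{k(\cdot/r)})<0$ for every $b\ne0$ in that space. As
$u_{k(\cdot/r)}$ depends linearly on $b$, this provides the required subspaces.
\end{proof}

\end{document}
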